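\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\map}{\mathfrak{S}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}

\title{One Glimpse Is Enough:\\ Universal Algorithms for Every Subadditive Cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{universal} algorithm decides in advance how it will serve every request that might arrive. Gupta, Kehne and Levin (SODA '24) showed that for set cover, one sample from each input distribution is enough to make these decisions $O(\log mn)$-competitive.

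We show that a guarantee of this kind needs no covering structure. Suppose that each of $n$ requests must be served by one of at most $L$ actions, and that the cost is an \emph{arbitrary monotone subadditive} function of the actions used. We prove that one sample from each distribution suffices for an $O(\log^5(Ln))$-competitive universal algorithm. A ratio of $\widetilde\Omega(\log^2 n)$ is unavoidable when $L=n$, even for adaptive algorithms that know the distributions.

For \emph{submodular} costs we remove the dependence on $n$ and make the algorithm efficient. Six calls to any offline $\gamma$-approximation give a universal algorithm with ratio $O(\gamma\log L)$. For $\gamma=1$ this is optimal up to a $\log\log L$ factor. As applications, we extend the polynomial-time $O(\log mn)$ bound from set cover to facilities with arbitrary monotone submodular costs, and we improve universal stochastic multicut from $O(\log^2N)$ to $O(\log N\log\log N)$ on $N$-vertex graphs with polynomially bounded costs.
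\end{abstract}

\section{Introduction}

An instance of \textsc{CostAllocation} has a finite set $\A$ of \emph{actions} and a monotone cost function $f:2^{\A}\to\mathbb R_{\ge0}$ with $f(\emptyset)=0$. A \emph{request} is a nonempty menu of at most $L$ actions. Given a list $U$ of $n$ requests, we pick an action from every menu and pay $f$ of the set of actions picked.

Set cover is the case of additive $f$, where the menu of an element consists of the sets containing it. Submodular $f$ captures non-metric facility location, Min-Rep, and network design with $L$ candidate paths per demand. Subadditive $f$ also captures objectives under which requests compete with each other. Examples are makespan, congestion, any monotone norm of a load vector, and the number of members of a downward-closed family needed to cover the chosen actions.

A \emph{universal} algorithm fixes a map $\map$ from requests to actions before it sees $U$, and then pays $f(\map(U))$. It is therefore an online algorithm that ignores both the arrival order and its own past. With no information about $U$, its competitive ratio is polynomial already for set cover \cite{JLN05}. Stochastic information helps a great deal. For known i.i.d.\ requests, Garg et al.\ \cite{GGLS08} obtained constant ratios for several metric problems, and Grandoni et al.\ \cite{GGL13} obtained a logarithmic ratio for set cover. Gupta, Kehne and Levin \cite{GKL24} then gave an $O(\log mn)$-competitive algorithm for set cover with $m$ sets in the \emph{1-sample prophet} model. There the requests come from $n$ different distributions, and the algorithm sees one sample from each.

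Each of these results needs an ingredient built for the problem at hand. The reduction of \cite{GKL24} applies to a broad class of covering problems, but it must be given a random-order online algorithm for each one. This leaves open which minimization problems have good universal algorithms at all. We show that every subadditive problem with menus of moderate size has one.

\subsection{Our Results}

Besides the prophet model, we consider the \emph{online-with-a-sample} model, in which an adversary picks $U$ and the algorithm sees a random $\alpha$-fraction of it in advance. Our main theorem covers both.

\begin{theorem}\label{thm:main}
For every monotone subadditive $f$, there is an $O(\log^5(Ln))$-competitive universal algorithm in the 1-sample prophet model, and an $O(\log^5(Ln)/\alpha)$-competitive universal algorithm in the online-with-a-sample model.
\end{theorem}

The bounds do not depend on the number of actions or, for a norm, on the dimension. The theorem makes no claim about running time. A polynomial-time version is unlikely, since offline Min-Rep is a special case and has superpolylogarithmic hardness \cite{Kor01}. The exponent $5$ cannot be lowered below $2$, and the factor $1/\alpha$ is needed.

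\begin{theorem}\label{thm:lower}
The following hold for monotone subadditive costs and all randomized online algorithms.
\begin{enumerate}
\item[(a)] For large $L$ and $\ln^7L\le n\le L$, the ratio in the prophet model is $\Omega\big(\frac{\log L\,\log n}{(\log\log L)^2}\big)$, even if the distributions are known.
\item[(b)] For $\alpha\le1/2$, the ratio in the online-with-a-sample model is $\Omega(1/\alpha)$, even if $L=2$.
\end{enumerate}
\end{theorem}

For submodular costs we beat the bound in (a) with a very simple algorithm. It splits the sample at random into two halves, solves both halves offline, and does this three times.

\begin{theorem}\label{thm:submod}
Let $f$ be monotone submodular, and suppose we have an offline $\gamma$-approximation algorithm. Six calls to it give a universal algorithm that is $O(\gamma\log L)$-competitive in the 1-sample prophet model and $O(\gamma\log L/\alpha)$-competitive in the online-with-a-sample model. There are also algorithms with ratio $O(\gamma\log L)$ in the 2-stage prophet model and $O(\gamma\log L\log n)$ in random order.
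\end{theorem}

Unweighted set cover with known i.i.d.\ requests already has a lower bound of $\Omega(\log L/\log\log L)$ \cite{GGL13}. So, up to a $\log\log L$ factor and ignoring computation, the worst submodular problem with one sample is no harder than set cover with full knowledge. In adversarial order the picture is different: Min-Rep with $m$ actions has ratio $\exp(\Omega(\sqrt{\log m}))$ \cite{HLMT26}.

\begin{corollary}\label{cor:apps}
In the 1-sample prophet model there are polynomial-time universal algorithms with the following ratios.
\begin{enumerate}
\item[(a)] $O(\log mn)$ for assigning clients to $m$ facilities, where facility $i$ charges an arbitrary monotone submodular function $f_i$ of its clients.
\item[(b)] $O(\log N\log\log(NC))$ for multicut in an $N$-vertex graph with edge costs in $[1,C]$.
\end{enumerate}
\end{corollary}

Part (a) contains the 1-sample prophet bounds of \cite{GKL24} for set cover and non-metric facility location. For polynomial $C$, part (b) improves the $O(\log^2N)$ bound of \cite{GGL13}, which needs a known i.i.d.\ distribution.

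\subsection{Techniques and Overview}

Consider first a subadditive problem with $L=2$. To choose an action for a request $v$, add $v$ to each of $O(\log n)$ small subsamples, solve each one optimally, and take a majority vote. Votes for different requests are not coordinated, yet their outcomes are cheap together. The reason is that a winning action lies, with probability $1/\mathrm{polylog}(n)$, in the optimal solution of a random subsample of the \emph{whole input}. Hence polylogarithmically many such solutions contain all the winners, and subadditivity bounds the cost. These solutions involve unseen requests and appear only in the analysis.

With large menus the winner may get only a $1/L$ share of the vote, and this argument loses a factor of $L$. In Section~\ref{sec:subadd} we therefore use the vote only to \emph{certify} actions proposed by a learned rule. A constant fraction of the requests is certified, and we repeat on the rest.

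To learn the rule, we use the minimax theorem to assume a known prior on the input. If the optimal actions were revealed on $O(\log L)$ subsamples, then the optimal actions on the next subsample would be nearly independent. Independent draws from the posterior would then contain a large cheap set. The algorithm does not see these optimal actions, but there are few enough possibilities that it can try them all and test them on further subsamples.

For submodular costs (Section~\ref{sec:submod}) we show that \emph{every} cheap solution for the sample is useful on unseen requests. A small random part of the solution already gives most sampled requests a low marginal cost, and this part has too short a description to overfit. This bounds the quantiles of the marginal cost of an unseen request. The bound is too weak to control the mean for one solution, but it does control the minimum over three. Section~\ref{sec:apps} contains the applications.

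\subsection{Related Work}

The algorithms of \cite{GGLS08} rely on strict cost shares, as in boosted sampling \cite{GPRS04}. Lemma~\ref{lem:three} below supplies such cost shares, in expectation, for every submodular problem. The algorithm of \cite{GKL24} relies on the random-order set cover algorithm of \cite{GKL21}.

Argue et al.\ \cite{AFGS22} studied Steiner tree, facility location and load balancing with a sample. Hebbar et al.\ \cite{HKL26} settled a conjecture of \cite{GKL24} with an adaptive $O(\log(1/\alpha)\log m+\log n)$-competitive algorithm for set cover. They note that it is unclear whether a generic approximation algorithm can replace the random-order one. Theorem~\ref{thm:submod} shows that for the guarantees of \cite{GKL24} it can, at the price of a factor $O(\log L)$.

Adaptive algorithms with polylogarithmic ratios are known for load balancing under symmetric norms \cite{KMS23,KMPS26}. For \emph{maximizing} subadditive welfare, constant-factor prophet inequalities are known, even from one sample \cite{CC23,CD26}. We know of no earlier universal algorithm with a polylogarithmic ratio for general subadditive or submodular costs.

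We borrow several ideas. Conditioning on a few variables to decorrelate the rest is the pinning argument of \cite{Mon08,RT12}. Kesselheim et al.\ \cite{KMPS26} design online algorithms by combining minimax with posteriors. From learning theory we use Occam's razor \cite{BEHW87}, sample compression \cite{LW86}, boosting \cite{Sch90}, and the idea of combining three hypotheses \cite{AHLZ24}. Our lower bound uses hidden polynomials and a Johnson-type count, as does \cite{HLMT26}.

\section{Preliminaries}

We assume $n,L\ge2$. Let $\V$ be the finite set of all possible requests. Lists may contain repeats, and $\opt(U)$ is the least cost of serving the list $U$. The cheapest action of a request $v$ costs $\mu_v:=\min_{a\in v}f(\{a\})$, which is at most $\opt(U)$ if $v\in U$. A function $f$ is subadditive if $f(A\cup B)\le f(A)+f(B)$. We write $f(B\mid Z):=f(B\cup Z)-f(Z)$, and $f$ is submodular if this is nonincreasing in $Z$.

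We write $H$ for entropy in nats. For distributions $P,Q$ on a finite set and any function $g$, we use the standard inequality
\begin{equation}\label{eq:dv}
\E_P[g]\le\KL(P\,\|\,Q)+\ln\E_Q[e^g].
\end{equation}
We also need the following case of the concentration inequality for configuration functions.

\begin{fact}[\cite{BLM00}]\label{fact:blm}
Let $f$ be monotone, let $k\ge0$, and let $\xi_1,\dots,\xi_r$ be independent random variables in $\A\cup\{\bot\}$. Let $M$ be the largest size of an index set $Y$ such that $\xi_i\ne\bot$ for all $i\in Y$ and $f(\{\xi_i:i\in Y\})\le k$. Then $\ln\E[e^M]\le(e-1)\E[M]\le2\E[M]$.
\end{fact}

\paragraph{Online Models.} An algorithm is $\Gamma$-competitive if its expected cost is at most $\Gamma$ times the expected optimum.
\begin{enumerate}
\item In the \emph{1-sample prophet} model, the input is $V=(v_1,\dots,v_n)$ with independent $v_t\sim D_t$. The algorithm first sees an independent copy $\widehat V=(\hat v_1,\dots,\hat v_n)$. A universal map may depend on the index $t$ as well as on $v_t$. Only Section~\ref{sec:subadd} uses this freedom.
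\item In the \emph{online-with-a-sample} model, $U$ is arbitrary. The algorithm first sees an \emph{$\alpha$-sample}, which contains each entry independently with probability $\alpha$.\footnote{The main model of \cite{GKL24} samples exactly $\alpha n$ entries. Such a sample can imitate an $(\alpha/2)$-sample except with probability $e^{-\alpha n/6}$. Using cheapest actions in that event adds $O(1/\alpha)$ to the ratio.} The entries then arrive in adversarial order.
\item In the \emph{2-stage prophet} model there is an integer markup $r\ge1$, and the algorithm sees $r$ samples of each $D_t$. It first buys a set $Z$ for $f(Z)$. It then pays $r\cdot f(B\mid Z)$ for the actions $B$ that serve $V$. The benchmark is the best such policy that knows the distributions.
\item In the \emph{random-order} model there is no sample, and an arbitrary list arrives in uniformly random order.
\end{enumerate}

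\section{Subadditive Costs}\label{sec:subadd}

In this section $f$ is monotone and subadditive. The algorithm knows $f$, $L$, $n$ and $\alpha$. We prove the following sharper form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:sample}
There is a randomized algorithm that, given an $\alpha$-sample of a list $U$ of at most $n$ requests, outputs a map $\map$ with $\map(v)\in v$ for all $v\in\V$ and
\[
\E[f(\map(U))]\le O\Big(\frac{\log^3n\,(\log n+\log^2L)}{\alpha}\Big)\cdot\opt(U).
\]
\end{theorem}

\paragraph{Windows.} Set
\[
N_1=\lceil2\ln L\rceil,\quad N_2=\lceil8N_1\ln L\rceil,\quad N_3=\lceil384\ln n\rceil,\quad J=\lceil128\ln n\rceil,\quad
\beta=\frac{\alpha}{J(N_1+N_2+N_3)}.
\]
A \emph{window} of a list $R$ is the set $X\subseteq\V$ of distinct requests in a $\beta$-sample of $R$. Different requests belong to $X$ independently. Put $p_v:=\Pr[v\in X]$ and $w(R):=\sum_vp_v$. Then $p_v\ge\beta$ for $v\in R$, and $w(R)\le\beta|R|$.

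One $\alpha$-sample of $U$ yields $J(N_1+N_2+N_3)$ \emph{independent} windows of $U$. Indeed, in that many independent $\beta$-samples, an entry appears at least once with probability at most $\alpha$. So we can put the unsampled entries in no window, and draw the memberships of each sampled entry from the distribution that makes the overall law correct.

\paragraph{Rules.} Fix a budget $k>0$, and call a set of actions \emph{cheap} if it costs at most $k$. A \emph{rule} is a map $\lambda$ with $\lambda(v)\in v$ for all $v\in\V$. For $X\subseteq\V$, let $G_\lambda(X)$ be a largest $Y\subseteq X$ such that $\lambda(Y)$ is cheap, with ties broken in a fixed way. The \emph{score} of $\lambda$ on $R$ is
\[
s_R(\lambda):=\E\,|G_\lambda(X)|,\qquad X\text{ a window of }R.
\]
The score is at most $w(R)$. Our key lemma says that a constant fraction of this can be achieved from a few windows.

\begin{lemma}[Learning]\label{lem:learn}
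There is a randomized procedure $\textsc{Learn}_k$ that maps $N_1+N_2$ subsets of $\V$ to a rule $\lambda$, with the following property. If it is given independent windows of a list $R$ with $|R|\le n$ and $\opt(R)\le k$, then $\E[s_R(\lambda)]\ge w(R)/16$.
\end{lemma}

The proof is in Appendix~\ref{app:deferred}. Algorithm~\ref{alg:certify} uses the procedure to build a partial map $\map_k$.

\begin{algorithm}[H]
\caption{\textsc{LearnAndCertify}$(k)$}\label{alg:certify}
\begin{algorithmic}[1]
\State Start with $\map_k$ undefined everywhere.
\For{$J$ rounds}
\State Take $N_1+N_2+N_3$ fresh windows of $U$. Delete the requests on which $\map_k$ is defined.
\State Let $\lambda$ be the output of $\textsc{Learn}_k$ on the first $N_1+N_2$ windows.
\For{each $v\in\V$ on which $\map_k$ is undefined}
\If{$v\in G_\lambda(X\cup\{v\})$ for at least $N_3/64$ of the last $N_3$ windows $X$}
\State Set $\map_k(v)\gets\lambda(v)$. \Comment{$v$ is certified}
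\EndIf
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

Consider one round, and condition on the earlier ones. Let $R$ be the list of entries of $U$ on which $\map_k$ is still undefined. After the deletions, the windows of this round are independent windows of $R$. Given $\lambda$, define
\[
x_v:=\Pr[v\in G_\lambda(X\cup\{v\})],\qquad X\text{ a window of }R.
\]
Conditioned on containing $v$, a window has the law of $X\cup\{v\}$. Therefore
\begin{equation}\label{eq:marginal}
\Pr[v\in G_\lambda(X)]=p_vx_v\qquad\text{and}\qquad s_R(\lambda)=\sum_vp_vx_v.
\end{equation}
Chernoff bounds give two estimates. If $x_v<1/128$, then $v$ is certified with probability at most $e^{-N_3/384}\le1/n$. If $x_v\ge1/32$, then $v$ is certified with probability at least $1-e^{-N_3/256}\ge1/2$.

\begin{lemma}[Certified actions are cheap together]\label{lem:sound}
For every $k$, each action assigned by $\map_k$ costs at most $k$. The set of actions assigned by $\map_k$ to requests of $U$ has expected cost at most $\Gamma k$, where $\Gamma:=J(128\ln n/\beta+3)$.
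\end{lemma}

\begin{proof}
A certified action lies in a cheap set, which gives the first claim. For the second, fix a round and its rule $\lambda$. Let $B$ be the set of $v\in R$ with $x_v\ge1/128$. Draw $\lceil128\ln n/\beta\rceil$ independent windows $X$ of $R$, for the analysis only. By \eqref{eq:marginal}, each $v\in B$ lies in none of the sets $G_\lambda(X)$ with probability at most $1/n$. So for some outcome, these sets miss at most one request of $B$. The action of that request is cheap, because $x_v>0$. Subadditivity now gives
\[
f(\lambda(B))\le k(128\ln n/\beta+2).
\]
In expectation, at most one request of $R$ outside $B$ is certified, and each such request adds at most $k$. Sum over the $J$ rounds.
\end{proof}

\begin{lemma}[Almost every request is certified]\label{lem:complete}
If $\opt(U)\le k$, then the expected number of distinct requests of $U$ on which $\map_k$ stays undefined is at most $1/n$.
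\end{lemma}

\begin{proof}
In every round $\opt(R)\le k$. By \eqref{eq:marginal} and Lemma~\ref{lem:learn}, the expected decrease of $w(R)$ in the round is at least
\[
\frac12\,\E\sum_{v:\,x_v\ge1/32}p_v\ \ge\ \frac12\Big(\E[s_R(\lambda)]-\frac{w(R)}{32}\Big)\ \ge\ \frac{w(R)}{64}.
\]
After $J$ rounds, $\E[w(R)]\le e^{-J/64}\beta n\le\beta/n$. Each remaining request contributes at least $\beta$ to $w(R)$.
\end{proof}

It remains to choose the budget without knowing $\opt(U)$.

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Call the integer powers of two in $[\mu_v,n\mu_v]$ the \emph{levels} of $v$. Run Algorithm~\ref{alg:certify} for every level of every request in $\V$, using the same windows for all runs. Set $\map(v)=\map_k(v)$ for the smallest level $k$ of $v$ at which this is defined. If there is none, give $v$ its cheapest action.

If $\opt(U)=0$, then every request of $U$ gets an action of cost $0$. Otherwise let $k^*$ be the power of two in $[\opt(U),2\opt(U))$, and split the distinct requests of $U$ into three classes.
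\begin{itemize}
\item Requests served at a level $k\le k^*$. By Lemma~\ref{lem:sound}, their expected cost is at most $\sum_{k\le k^*}\Gamma k\le2\Gamma k^*$.
\item Other requests with $n\mu_v<k^*$. All their levels are below $k^*$, so they get their cheapest actions. These cost at most $k^*$ in total.
\item All remaining requests. For these, $k^*$ is a level and $\map_{k^*}(v)$ is undefined. By Lemma~\ref{lem:complete} their expected number is at most $1/n$, and each costs at most $n\mu_v\le n\,\opt(U)$.
\end{itemize}
The total is at most $(4\Gamma+3)\opt(U)$, and $\Gamma=O(\log^3n\,(\log n+\log^2L)/\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the prophet model remains, and a standard hybrid argument handles it. Pick a uniformly random $I\subseteq[n]$. Form the list whose $t$-th entry is $\hat v_t$ for $t\in I$ and $v_t$ for $t\notin I$. This list has the law of $V$ and is independent of $I$, so $(\hat v_t)_{t\in I}$ is a $\frac12$-sample of it. The map that Theorem~\ref{thm:sample} builds from this sample therefore serves $(v_t)_{t\notin I}$ at expected cost $O(\log^5(Ln))\,\E[\opt(V)]$. By symmetry, a second map built from $(\hat v_t)_{t\notin I}$ serves $(v_t)_{t\in I}$ within the same bound.
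\end{proof}

\section{Submodular Costs}\label{sec:submod}

From now on $f$ is monotone and submodular, and $\Lambda:=\ln(L+1)$. For a set $Z$ of actions, let $\map_Z(v)$ be an action of $v$ with the least marginal cost given $Z$. Define
\[
\kappa(v\mid Z):=\min_{a\in v}f(\{a\}\mid Z),\qquad\rho_U(Z):=\sum_{v\in U}\kappa(v\mid Z),
\]
where the sum counts repeats. Both quantities are nonincreasing in $Z$, and
\begin{equation}\label{eq:cost}
f(\map_Z(U))\le f(Z)+\rho_U(Z).
\end{equation}
We assume that the offline algorithm shuffles its input first, so that the order of a list does not matter.

\begin{algorithm}[H]
\caption{\textsc{SixHalves}}\label{alg:six}
\begin{algorithmic}[1]
\State $Z\gets\emptyset$.
\For{three rounds}
\State Split the sample into two lists by flipping a fair coin for each entry.
\State Run the offline algorithm on each list, and add both solutions to $Z$.
\EndFor
\State \Return $\map_Z$.
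\end{algorithmic}
\end{algorithm}

The analysis rests on the next lemma, proved in Appendix~\ref{app:deferred}. It allows partial solutions because Section~\ref{sec:apps} needs them.

\begin{lemma}[Cheap solutions generalize]\label{lem:general}
Fix a list $(u_1,\dots,u_n)$, weights $w_i\ge0$ with sum $W$, and $p,q\in(0,1]$. Let $S$ be a $q$-sample of $[n]$. Suppose that an arbitrary randomized procedure, given $S$, picks $S'\subseteq S$ and an action $a_i\in u_i$ for each $i\in S'$. Let $A$ be the set of these actions. Then
\[
\E\sum_{i=1}^n\min\{w_i,\kappa(u_i\mid A)\}\ \le\ \frac2q\Big(\frac{\E[f(A)]}{p}+\E\sum_{i\in S\setminus S'}w_i\Big)+2p\Lambda W.
\]
\end{lemma}

Let $Z_3(U)$ be the union of the offline solutions for three independent $\frac12$-samples of $U$. Let $U_{-i}$ be $U$ without its $i$-th entry.

\begin{lemma}[Three solutions suffice]\label{lem:three}
For every list $U=(u_1,\dots,u_n)$,
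\[
\sum_i\E[\kappa(u_i\mid Z_3(U_{-i}))]\le384\,\gamma\Lambda\,\opt(U).
\]
\end{lemma}

\begin{proof}
Put $K:=\gamma\,\opt(U)$. Let $Y_i$ be the value of $\kappa(u_i\mid A)$ when $A$ is the offline solution for a $\frac12$-sample of $U_{-i}$. For $\delta\in(0,1]$ define the quantiles
\[
w_i(\delta):=\max\{y:\Pr[Y_i\ge y]\ge\delta\},\qquad W(\delta):=\sum_iw_i(\delta).
\]
Apply Lemma~\ref{lem:general} to the offline algorithm with these weights, and with $q=\frac12$, $S'=S$ and $p=\delta/(8\Lambda)$. With probability at least $\delta/2$ we have $i\notin S$ and $\kappa(u_i\mid A)\ge w_i(\delta)$. Hence
\[
\frac\delta2W(\delta)\le\frac{32K\Lambda}{\delta}+\frac\delta4W(\delta),\qquad\text{so}\qquad W(\delta)\le\frac{128K\Lambda}{\delta^2}.
\]
The function $w_i$ is nonincreasing, and $w_i(\delta)$ has the law of $Y_i$ when $\delta$ is uniform. So the minimum of three independent copies of $Y_i$ has the law of $w_i(\delta)$, where $\delta$ has density $3\delta^2$. Since $\kappa(u_i\mid Z_3(U_{-i}))$ is at most such a minimum, the sum in the lemma is at most
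\[
\int_0^13\delta^2\,W(\delta)\,d\delta\le384K\Lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:submod}]
The set $Z$ built by Algorithm~\ref{alg:six} has expected cost at most $6\gamma$ times the optimum of its sample. By \eqref{eq:cost}, it remains to bound the marginal costs.

\emph{Prophet.} Fix $t$. The three halves that do not contain the entry $\hat v_t$ are independent $\frac12$-samples of $\widehat V_{-t}$, so $Z$ contains a copy of $Z_3(\widehat V_{-t})$. The pairs $(v_t,\widehat V_{-t})$ and $(\hat v_t,\widehat V_{-t})$ have the same law. Thus
\[
\E[\rho_V(Z)]\le\sum_t\E[\kappa(\hat v_t\mid Z_3(\widehat V_{-t}))]\le384\gamma\Lambda\,\E[\opt(V)].
\]

\emph{With a sample.} Let $S$ be the sample. Sampled entries have marginal cost $0$, and $Z$ contains a copy of $Z_3(S)$. Adding one entry to an outcome of $S$ multiplies its probability by $\alpha/(1-\alpha)$. Hence
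\[
\E[\rho_U(Z)]\le\E\sum_{i\notin S}\kappa(u_i\mid Z_3(S))=\frac{1-\alpha}{\alpha}\,\E\sum_{i\in S}\kappa(u_i\mid Z_3(S_{-i}))\le\frac{384\gamma\Lambda}{\alpha}\opt(U).
\]

\emph{Two stages.} Treat the samples as one sample from each of $rn$ distributions, and buy $Z$ in the first stage. By the prophet case, $\E[f(Z)+r\rho_V(Z)]$ is $O(\gamma\Lambda)$ times the expected optimum for $r$ independent inputs together. One solution for these inputs is the benchmark's first-stage set together with its $r$ second-stage sets. By submodularity, its expected cost is at most the benchmark.

\emph{Random order.} Serve $u_1$ by its cheapest action. At each time $t=1,2,4,\dots$, compute $Z=Z_3(u_1,\dots,u_t)$ and serve the next $t$ requests with $\map_Z$. Each of them is exchangeable with $u_1,\dots,u_t$. Lemma~\ref{lem:three}, applied to these $t+1$ requests, bounds its expected marginal cost by $384\gamma\Lambda\,\opt(U)/(t+1)$. Sum over the $O(\log n)$ phases.
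\end{proof}

\section{Polynomial-Time Applications}\label{sec:apps}

For set cover, Theorem~\ref{thm:submod} with the greedy algorithm gives $O(\log L\log n)$. We can turn this product into a sum by using partial solutions. A \emph{$\gamma$-partial algorithm} takes a list $S$ with nonnegative weights. It serves entries carrying at least $15/16$ of the weight, at cost at most $\gamma\,\opt(S)$.

\begin{theorem}\label{thm:partial}
For monotone submodular $f$, $O(\log n)$ calls to a $\gamma$-partial algorithm give an $O(\gamma\log(Ln))$-competitive universal algorithm in the 1-sample prophet model.
\end{theorem}

\begin{proof}
We first describe one \emph{run} on a fixed list $U$. Put $K:=\gamma\,\opt(U)$ and $J:=\lceil\log_4n\rceil$, and start with $Z_J=\emptyset$. For $j=J,\dots,1$, take an independent $2^{-j-1}$-sample of $U$ and give each sampled request $v$ the weight $\kappa(v\mid Z_j)$. Obtain $Z_{j-1}$ by adding the output of the partial algorithm to $Z_j$.

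Lemma~\ref{lem:general} with $p=1/(16\Lambda)$ and $q=2^{-j-1}$ gives
\[
\E[\rho_U(Z_{j-1})]\le64\cdot2^j\Lambda K+\tfrac14\E[\rho_U(Z_j)].
\]
Since $\rho_U(\emptyset)\le n\,\opt(U)$, it follows that $\E[\rho_U(Z_0)]\le256\Lambda K+\opt(U)$. Also $f(Z_0)\le JK$.

A run reads each entry with probability at most $1/2$. So we can couple two runs on $\widehat V$, independently for each index, such that no entry is read by both. Output $\map_Z$, where $Z$ is the union of their results. If a run does not read $\hat v_t$, then $v_t$ and $\hat v_t$ have the same expected marginal cost with respect to its result. Every $t$ is unread by some run, so $\E[\rho_V(Z)]\le2(256\gamma\Lambda+1)\E[\opt(V)]$. Now apply \eqref{eq:cost}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
(a) The actions are facility--client pairs, $f$ is the sum of the $f_i$, and $L\le m$. Merge repeated clients by adding their weights. We use the greedy algorithm of \cite{ST10}. Each step finds a facility $i$ and a set $B$ of unserved clients, with weight $w(B)>0$, that minimize $f_i(B)/w(B)$. This takes polynomial time by submodular minimization.

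If the unserved weight is $W'$, then comparing with an optimal solution shows that $f_i(B)\le\opt(S)\cdot w(B)/W'$. Stop once at most $1/16$ of the weight is unserved. The last step costs at most $\opt(S)$, and the earlier ones cost at most $\ln16\cdot\opt(S)$ in total. So this is a $(1+\ln16)$-partial algorithm, and Theorem~\ref{thm:partial} applies.

(b) As in \cite{GGL13}, we reduce to trees. By R\"acke's theorem \cite{Rac08} (see \cite{CLLZ22} for the height bound), we can sample in polynomial time a tree of height $O(\log(NC))$ with the following properties.
\begin{itemize}
\item Its nodes are mapped to graph vertices, bijectively on the leaves. Each tree edge is mapped to a graph path between the images of its ends.
\item Each tree edge $e$ has cost $y_e$ equal to that of the graph cut induced by removing $e$.
\item For every graph edge $g$ of cost $c_g$, the tree edges whose paths use $g$ have expected total cost $O(\log N)\,c_g$.
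\end{itemize}
Take the tree edges as actions, with additive costs $y$. The menu of a terminal pair is its tree path, so $L=O(\log(NC))$, and an action is carried out by buying its graph cut. Given a multicut in the graph, the tree edges whose paths meet it form a multicut in the tree. So the expected tree optimum is $O(\log N)$ times the graph optimum. Apply Theorem~\ref{thm:submod} with the $2$-approximation for multicut in trees \cite{GVY97}.
\end{proof}

\section{Conclusion}

Subadditivity and menus of moderate size are enough for a universal algorithm from one sample. For $L=n$, the optimal exponent of $\log n$ lies between $2$ and $5$, and we leave it open. The procedure $\textsc{Learn}_k$ comes from the minimax theorem. It would be valuable to replace it by one that makes polynomially many calls to an offline solver. Finally, our bounds are weak when menus are exponentially large, as in set multicover with large demands or directed network design with long paths.

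\appendix
\section{Deferred Proofs}\label{app:deferred}

\subsection{Learning a Rule}

\begin{proof}[Proof of Lemma~\ref{lem:learn}]
There are finitely many lists $R$ with $|R|\le n$ and $\opt(R)\le k$, and finitely many deterministic procedures. Apply the minimax theorem to the expected value of $s_R(\lambda)-w(R)/16$. It then suffices to make this expectation nonnegative when $R$ is drawn from an arbitrary known prior. Fix the prior and put $w:=\E[w(R)]$. For each $R$, fix an optimal solution $a^*$ that gives equal requests the same action.

\emph{Step 1: optimal actions become nearly independent.} Let $X_1,X_2,\dots$ be windows of $R$, independent given $R$. Put $I_{j,v}:=\one[v\in X_j]$. Let $Y_{j,v}$ be $a^*(v)$ if $v\in X_j$, and $\bot$ otherwise. Write $Y_j=(Y_{j,v})_{v\in\V}$ and $F_j=(Y_1,\dots,Y_j)$. Define
\[
\Phi_j:=\sum_{v\in\V}H(Y_{j+1,v}\mid F_j,I_{j+1,v}),\qquad\text{so that}\qquad0\le\Phi_j\le w\ln L.
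\]
Let $\pi_v(\cdot\mid F_j)$ be the law of $a^*(v)$ given $F_j$ and $v\in X_{j+1}$. Where this condition has probability zero, take any distribution on the menu $v$.

Given $F_j$ and $X_{j+1}$, let $P$ be the joint law of $(a^*(v))_{v\in X_{j+1}}$, and let $Q$ be the product of the $\pi_v(\cdot\mid F_j)$ over $v\in X_{j+1}$. Then
\[
\E[\KL(P\,\|\,Q)]=\Phi_j-H(Y_{j+1}\mid F_j,X_{j+1}).
\]
We bound the last entropy from below:
\begin{align*}
H(Y_{j+1}\mid F_j,X_{j+1})
&\ge\sum_vH\big(Y_{j+1,v}\mid F_j,\,I_{j+1,v},\,(Y_{j+1,u})_{u\ne v}\big)\\
&=\sum_vH\big(Y_{j+2,v}\mid F_j,\,I_{j+2,v},\,(Y_{j+1,u})_{u\ne v}\big)\ \ge\ \Phi_{j+1}.
\end{align*}
The first step uses the chain rule, and both inequalities use that conditioning does not increase entropy. The equality holds because, given $R$, all the variables $Y_{i,u}$ are independent and $Y_{j+2,v}$ has the law of $Y_{j+1,v}$. Now choose $j$ uniformly from $\{0,\dots,N_1-1\}$. Telescoping gives
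\begin{equation}\label{eq:pin}
\E[\KL(P\,\|\,Q)]\le\frac{w\ln L}{N_1}\le\frac w2.
\end{equation}

\emph{Step 2: the posterior gives a good rule.} Let $\lambda^*$ be the rule that draws $\lambda^*(v)$ from $\pi_v(\cdot\mid F_j)$, independently for each $v\in\V$. Condition on $j$, $F_j$ and $X_{j+1}$. For an assignment of actions to $X_{j+1}$, let $M$ be the largest number of its requests whose actions form a cheap set. Under $P$ all the actions come from one optimal solution, so $M=|X_{j+1}|$. By \eqref{eq:dv} and Fact~\ref{fact:blm},
\[
|X_{j+1}|\le\KL(P\,\|\,Q)+2\,\E_Q[M].
\]
Under $Q$, the variable $M$ has the law of $|G_{\lambda^*}(X_{j+1})|$. Moreover, $X_{j+1}$ is independent of $\lambda^*$ given $R$ and $j$. Taking expectations and using \eqref{eq:pin}, we get $\E[s_R(\lambda^*)]\ge w/4$.

\emph{Step 3: trying all possibilities.} The procedure chooses $j$ as above. It sees $X_1,\dots,X_j$, but not the actions recorded in $F_j$. Let $\mathcal H$ be the set of all assignments of actions to the requests in $X_1\cup\dots\cup X_j$. Then $\E[\ln|\mathcal H|]\le N_1w\ln L$. Each $h\in\mathcal H$ determines a candidate value of $F_j$, from which the procedure draws a rule $\lambda_h$ as in Step 2. The correct assignment $h^*$ gives a rule distributed as $\lambda^*$.

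The procedure then takes $N_2$ further windows $X'_t$. It outputs $\lambda_{\hat h}$, where $\hat h$ maximizes
\[
T(h):=\sum_{t=1}^{N_2}|G_{\lambda_h}(X'_t)|.
\]
Condition on $R$, $\mathcal H$ and all the rules $\lambda_h$. Fact~\ref{fact:blm}, applied to each window, gives
\[
\E\exp\big(T(h)-2N_2s_R(\lambda_h)\big)\le1\qquad\text{for every }h\in\mathcal H.
\]
Summing over $h$ and using Jensen's inequality,
\[
\E[T(\hat h)-2N_2s_R(\lambda_{\hat h})]\le\ln|\mathcal H|.
\]
Also $\E[T(\hat h)]\ge\E[T(h^*)]=N_2s_R(\lambda_{h^*})$. Removing the conditioning, we conclude that
\[
\E[s_R(\lambda_{\hat h})]\ge\frac12\Big(\frac w4-\frac{N_1w\ln L}{N_2}\Big)\ge\frac w{16}.\qedhere
\]
\end{proof}

\subsection{Generalization for Submodular Costs}

\begin{proof}[Proof of Lemma~\ref{lem:general}]
Renumber so that $w_1\ge\dots\ge w_n$, and put $w_{n+1}=0$. Let $Q$ be a $p$-sample of $S$, independent of the procedure given $S$. A \emph{guess} $h$ assigns to each $i\in[n]$ a value $h_i\in u_i\cup\{\bot\}$. Let $h_{<i}$ be the set of actions $h_j\ne\bot$ with $j\in Q$ and $j<i$. Define $x_i(h)\in[0,1]$ by
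\[
w_i\,x_i(h)=\min\{w_i,\kappa(u_i\mid h_{<i})\},
\]
with $x_i(h)=0$ if $w_i=0$. The \emph{true} guess $h^*$ has $h^*_i=a_i$ for $i\in S'$, and $h^*_i=\bot$ otherwise. Since $h^*_{<i}\subseteq A$, it suffices to bound $\E\sum_iw_ix_i(h^*)$.

We first bound the sum over the sample. Condition on $S$ and the output of the procedure. For $i\in S'$, the event $i\in Q$ has probability $p$ and is independent of $h^*_{<i}$. So
\[
p\,\E\sum_{i\in S'}f(\{a_i\}\mid h^*_{<i})=\E\sum_{i\in Q\cap S'}f(\{a_i\}\mid h^*_{<i})\le f(A),
\]
because the middle sum telescopes. Therefore
\begin{equation}\label{eq:insample}
\E\sum_{i\in S}w_ix_i(h^*)\le\frac{\E[f(A)]}p+\E\sum_{i\in S\setminus S'}w_i.
\end{equation}

We next compare the sample with the whole list, one prefix at a time. Put
\[
D_j(h):=\sum_{i\le j}\Big(\frac q2-\one[i\in S]\Big)x_i(h).
\]
For fixed $h$, the value $x_i(h)$ is determined by $Q\cap[i-1]$. For $x\in[0,1]$ we have
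\[
\E[e^{-x\one[i\in S]}]=1-q(1-e^{-x})\le e^{-qx/2}.
\]
Revealing the indices in order thus shows that $\E[e^{D_j(h)}]\le1$. Let $M_j$ be the average of $e^{D_j(h)}$ over all guesses, so that $\E[M_j]\le1$.

At least an $(L+1)^{-|Q\cap[j]|}$ fraction of the guesses agree with $h^*$ on $Q\cap[j]$, and they all have the same value of $D_j$. Hence $D_j(h^*)\le\ln M_j+\Lambda|Q\cap[j]|$. Jensen's inequality gives $\E[D_j(h^*)]\le pq\Lambda j$. Multiplying by $w_j-w_{j+1}\ge0$ and summing over $j$, we obtain
\[
\frac q2\,\E\sum_{i=1}^nw_ix_i(h^*)\le\E\sum_{i\in S}w_ix_i(h^*)+pq\Lambda W.
\]
Combining this with \eqref{eq:insample} proves the lemma.
\end{proof}

\section{Lower Bounds}

Both parts of Theorem~\ref{thm:lower} use a random input, so it suffices to consider deterministic algorithms.

\subsection{Known Distributions}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Take a prime $q\in[8\ln^3L,16\ln^3L]$. Put
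\[
r=\lfloor\tfrac12\log_qL\rfloor,\qquad d=\lfloor\tfrac12\log_qn\rfloor,\qquad\ell=rd.
\]
For large $L$ we have $1\le d\le r\le\ln L$, and so $q\ge8\ell r$. We prove a lower bound of $\ell/4$.

\emph{The cost.} A \emph{node} is a string over $\F_q$ of length less than $d$, and a \emph{leaf} is a string of length $d$. A \emph{world} $\theta$ assigns a polynomial $\theta_x$ of degree less than $r$ to every node $x$. Its \emph{signature} on a string $y$ is the string of the same length whose $j$-th symbol is $\theta_{y_1\cdots y_{j-1}}(y_j)$.

An action is a triple $(x,\sigma,P)$, where $x$ is a node, $\sigma\in\F_q^{|x|}$, and $P$ is a polynomial of degree less than $r$. A world \emph{covers} this action if its signature on $x$ is $\sigma$ and $\theta_x=P$. Let $f(A)$ be the least number of worlds that cover $A$. This function is monotone and subadditive.

\emph{The input.} Go through the nodes in order of decreasing length. At node $x$, issue one request for each $\xi\in\{1,\dots,r\}$. Its menu consists of all $(x,\sigma,P)$ with $P(\xi)=\eta$, for an independent uniform $\eta\in\F_q$. Menus have size at most $q^{d+r}\le L$. There are at most $q^d\le n$ requests, and we pad with requests for an extra action of cost zero. By interpolation one world serves all the requests, so $\opt=1$.

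\emph{The analysis.} Let the leaf $y$ extend a node $x$ of length $i$. The \emph{trace} of the action $(x,\sigma,P)$ at $y$ is the string $(\sigma,P(y_{i+1}))$. It is a prefix of the signature on $y$ of every world that covers the action.

Consider a request at $x$. The earlier actions that have a trace at $y$ belong to nodes of length at least $i$. Let $B(y)$ be the set of $(i+1)$-th symbols of their traces, and note that $|B(y)|\le\ell-1$. Call the chosen action \emph{fresh} for $y$ if $P(y_{i+1})\notin B(y)$. No world covers two actions that are fresh for the same leaf. So for every leaf $y$, the algorithm pays at least the number of actions that are fresh for $y$.

Fix the history before the request at $x$. Call a polynomial $P$ of degree less than $r$ \emph{stale} if $P(y_{i+1})\in B(y)$ for at least half of the leaves $y$ extending $x$. Suppose that $P_1,\dots,P_{4\ell}$ are distinct and stale. For each $y$, the number of $j$ with $P_j(y_{i+1})\in B(y)$ is at most $|B(y)|$ plus the number of pairs of these polynomials that agree at $y_{i+1}$. Two of them agree on fewer than $r$ points. Averaging over $y$ gives
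\[
2\ell\le\ell-1+8\ell^2r/q\le2\ell-1,
\]
which is a contradiction.

So fewer than $4\ell$ polynomials are stale. With probability at least $1-4\ell/q\ge1/2$, none of them satisfies $P(\xi)=\eta$. In that case the chosen action is fresh for at least half of the leaves extending $x$. Every leaf has $\ell$ requests at its prefixes. Hence a uniformly random leaf has at least $\ell/4$ fresh actions in expectation.
\end{proof}

\subsection{The Sampling Rate}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
We adapt the classical lower bound for load balancing \cite{ANR95}. The actions are the edges of a complete binary tree of depth $n=\lfloor1/\alpha\rfloor$. Let $f(A)$ be the largest number of edges of $A$ on one root--leaf path. This function is monotone and subadditive.

Choose a uniformly random root--leaf path. Its internal nodes arrive from the top down, and the menu of a node consists of the two edges to its children. Always choosing the edge that leaves the path costs $1$. The sample is empty with probability at least $1/4$. In that case each action of the algorithm lies on the path with probability $1/2$. So its expected cost is at least $n/8$.
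\end{proof}

\end{document}
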